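# Tropical covers and Bethe equations for the full twisted Gromov–Witten theory of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cavalieri, Johnson, Markwig and Ranganathan proved that stationary descendant invariants of curves are weighted counts of tropical covers. We extend their theorem to descendants of all cohomology classes. For closed targets we also allow arbitrary Hodge classes, the twistings that define local curves of any rank and, in positive target genus, any semisimple cohomological field theory. All multiplicities are explicit. We resum the count as a finite sum over partitions, with one Bethe-type equation for each. This gives the spectrum of the quantum double ramification hierarchy of every semisimple theory. In particular, it proves the conjecture of van Ittersum and Ruzza that the quantum KdV eigenvalues are shifted symmetric to all orders.

## 1. Introduction

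### Previous results

The main theorem of [CJMR] expresses the invariants $\langle\tau_{k_1}(\omega)\cdots\tau_{k_n}(\omega)\rangle$ of a curve, where $\omega$ is the point class, as counts of tropical covers. That paper also relates these counts to the Gromov–Witten/Hurwitz correspondence [OP1] and to operators on bosonic Fock space. The best related results I know are these.

* **Tropical counts.** The refinements [BGM, HL] remain stationary and untwisted. Oberdieck and Pixton [ObP] give a cycle-valued graph sum for an elliptic curve with point insertions. Its vertex terms are double ramification cycles.
* **Non-stationary insertions.** Okounkov and Pandharipande [OP2] determine the untwisted theory recursively by Virasoro constraints. Nekrasov [N] used the constraints to obtain an explicit partition function, and Buryak [Bu] solved them for an elliptic curve.
* **Twisted theories.** The results of [FP, CG, Te] reduce these to the untwisted theory through differential operators of infinite order. Bryan and Pandharipande [BP] solved local curves of rank two without descendants. For stable pairs on local curves of rank two, Schimpf [Sch] gave a descendant formula in terms of Bethe roots.
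* **Fock space.** The twisted analogues of the operators of [CJMR] are the quantum Hamiltonians of Buryak and Rossi [BR]. For quantum KdV, a formal eigenbasis exists [RY]. Closed formulas for the eigenvalues are known at order zero [Du] and order one [IR2] in the dispersion parameter. Following a suggestion of Zagier, van Ittersum and Ruzza [IR1, §1.2] conjectured that the eigenvalues are homogeneous shifted symmetric functions to all orders.

### What is new

1. **Theorem 1** is a tropical correspondence theorem for all insertions and for the twistings listed in §2.1. It contains the correspondence theorem of [CJMR] as its stationary untwisted case.
2. **Theorem 2** is a closed Gromov–Witten/Hurwitz formula for these twisted theories, in all genera and degrees.
3. **Theorem 3** gives the spectrum of the Buryak–Rossi Hamiltonians of any semisimple cohomological field theory (CohFT). **Corollary 4** proves the conjecture of [IR1].

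The main observation is that twisting a curve is exact at one loop. In the graph expansion of the twisting operator, each loop contributes the Euler class of the target, and on a curve the square of that class is zero.

The untwisted formula, Proposition 6, is a version of Nekrasov's solution, and I claim no novelty for it. It is proved here because I need a particular form, valid for relative targets. The shape of Theorem 2 is that of the Bethe/gauge formulas of [NS]. All series are formal, and twisted *relative* invariants are not evaluated here.

## 2. Statements

### 2.1 The theories

Let $X$ be a smooth projective curve of genus $h$. Fix ramification profiles $\eta=(\eta^1,\dots,\eta^m)$ of size $d\ge0$ over $m\ge0$ points. Put $\chi=2-2h-m$, and let $\ell(\eta)$ be the total number of parts.

We insert a class $\Omega$ whose complex degree is recorded by a formal variable $\kappa$. Each theory has a vector space $V$ with basis $e_1,\dots,e_N$, nonzero constants $\nu_a$, and two series $\rho(\psi)$ and $K(\psi,\psi')$. We call the indices $a$ *colours* and put $\mathbf 1=\sum_a\nu_a^{-1}e_a$. In the first two cases $N=1$ and $\nu_1=1$.

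**(R) Relative curves.** Here $h$ and $m$ are arbitrary, $\Omega=1$, $\rho=1$ and $K=0$.

**(L) Hodge classes and local curves.** Here $m=0$. For line bundles $\mathcal L_i$ on $X$ and constants $\mu_{ij}$, set
$$\Omega=\exp\sum_i\sum_{j\ge1}\mu_{ij}\kappa^j\operatorname{ch}_j(R\pi_*f^*\mathcal L_i),$$
where $\pi$ and $f$ are the universal curve and map. With $\mu_{i0}=0$ and Bernoulli numbers $B_1=-\frac12,\ B_2=\frac16,\dots$, put
$$\sigma_j=\sum_i\big(\mu_{ij}\kappa^j+\mu_{i,j+1}\kappa^{j+1}c_1(\mathcal L_i)\big),$$
$$\rho(\psi)=\exp\Big(-\sum_{r\ge1}\frac{B_r}{r!}\sigma_{r-1}\psi^{r-1}\Big),\qquad K=\frac{1-e^{-\sigma_0}\rho(\psi)\rho(\psi')}{\psi+\psi'}.$$
The trivial bundle gives all polynomials in the Chern classes of the Hodge bundle $\mathbb E$. The choice $\mu_{ij}=(-1)^j(j-1)!\,\mathsf t_i^{-j}$ gives the equivariant theory of the total space of $\bigoplus\mathcal L_i$, up to the factor $\prod_i\mathsf t_i^{\,g-1-d\deg\mathcal L_i}$.

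**(C) Semisimple theories.** Here $m=0$ and $h\ge1$. The class $\Omega$ is any semisimple CohFT with flat unit $\mathbf 1$, with its degree $j$ part multiplied by $\kappa^j$. The $e_a$ are orthonormal and satisfy $e_ae_b=\delta_{ab}\nu_ae_a$. If $R$ is the $R$-matrix of the theory [Te, PPZ], put
$$\rho(\psi)=R^{-1}(\kappa\psi),\qquad K=\frac{1-\rho(\psi)\rho(\psi')^{T}}{\psi+\psi'}.$$
Unmarked genus one components have weight $\Omega_{1,0}=N$. By the product formula [Be], this case includes the ancestor invariants of $\mathbb P^r\times X$.

In all cases put $\theta=\psi(\mathbf 1-\rho(\psi)\mathbf 1)$. For $i=(a,k)$ and $j=(b,l)$, let $\theta_i$ be the coefficient of $e_a\psi^k$ in $\theta$, and let $K_{ij}$ be the coefficient of $e_a\psi^k\otimes e_b\psi'^{\,l}$ in $K$. They lie in $\kappa H^{\rm even}(X)[\kappa]$, and only finitely many are nonzero modulo any power of $\kappa$.

The connected invariants are
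$$\Big\langle\prod_{i=1}^n\tau_{k_i}(e_{a_i}\gamma_i)\Big\rangle^\Omega_{g,d,\eta}=\int_{[\overline M_{g,n}(X,d,\eta)]^{\rm vir}}\Omega(e_{a_1},\dots,e_{a_n})\prod_i\psi_i^{k_i}\operatorname{ev}_i^*\gamma_i ,$$
for homogeneous $\gamma_i\in H^*(X)$. Their coefficient of $\kappa^j$ vanishes unless
$$2g-2+d\chi+\ell(\eta)+n=j+\sum_i\big(k_i+\tfrac12\deg\gamma_i\big).\tag{1}$$

### 2.2 Two universal series

Let $S(z)=\sinh(z/2)/(z/2)$. For a partition $\lambda$ and $j\ge2$, set
$$Q_j(\lambda)=\frac1{(j-1)!}\sum_{i\ge1}\Big[(\lambda_i-i+\tfrac12)^{j-1}-(-i+\tfrac12)^{j-1}\Big]+[z^j]\frac1{S(z)}.$$
Put $Q_0=1$, $Q_1=0$, and $Q_j=0$ for $j<0$. The ring of *shifted symmetric functions* is $\mathbb Q[Q_2,Q_3,\dots]$, where $Q_j$ has weight $j$.

For $\mathbf k\in\mathbb Z_{\ge0}^n$, write $|\mathbf k|=\sum k_i$ and $\|\mathbf k\|=|\mathbf k|-n$. Let $\binom{|\mathbf k|}{\mathbf k}$ be the multinomial coefficient. For $n\ge1$ define
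$$L_{\mathbf k}(x,y)=\sum_{\mathcal B}(-1)^{|\mathcal B|-1}(|\mathcal B|-1)!\prod_{B\in\mathcal B}\binom{|\mathbf k_B|}{\mathbf k_B}\frac{x^{\|\mathbf k_B\|+1}-y^{\|\mathbf k_B\|+1}}{(\|\mathbf k_B\|+1)!\,(x-y)}.$$
The sum is over set partitions $\mathcal B$ of $\{1,\dots,n\}$ with all $\|\mathbf k_B\|\ge0$. This polynomial is homogeneous of degree $\|\mathbf k\|$. For $j,j'\ge2$ put
$$\mathsf a_{\mathbf k}=-(\|\mathbf k\|+1)!\int_0^1L_{\mathbf k}(1,y)\,dy,\qquad \mathsf b^{j,j'}_{\mathbf k}=\tfrac12(j-1)!(j'-1)!\,[x^{j-1}y^{j'-1}]L_{\mathbf k}.$$
Both are zero if $\|\mathbf k\|<0$. Finally, define
$$W(t)=\sum_{n\ge1}\frac1{n!}\sum_{\mathbf k}\binom{|\mathbf k|}{\mathbf k}Q_{\|\mathbf k\|+3}\,t_{k_1}\cdots t_{k_n},$$
$$G(t)=\sum_{n\ge1}\frac1{n!}\sum_{\mathbf k}\Big(\mathsf a_{\mathbf k}Q_{\|\mathbf k\|+2}+\sum_{j,j'\ge 2}\mathsf b_{\mathbf k}^{j,j'}Q_jQ_{j'}\Big)t_{k_1}\cdots t_{k_n}.$$

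### 2.3 The tropical correspondence

**Covers.** Fix a connected metric graph $Y$ with first Betti number $h$ and $m$ ends. We require that $Y$ has a vertex and is not a point. For example, $(\mathbb P^1,0,\infty)$ corresponds to $\mathbb R$ with one bivalent vertex.

We use possibly disconnected tropical covers $\pi:\Gamma\to Y$ of degree $d$, with edge weights $w_e$ and profiles $\eta$ over the ends. As in [CJMR], a vertex $v$ over a vertex of $Y$ satisfies the local Riemann–Hurwitz condition. It carries the local Hurwitz number $H(v)$, counted with labelled preimages of the branch points.

The remaining vertices are called *special*. They are labelled, and lie over prescribed distinct interior points of edges or ends of $Y$, one over each point. A special vertex may be bivalent or isolated. Its *order* and its multiplicity are
$$o(v)=2g_v+\operatorname{val}(v),\qquad m(v)=[z^{2g_v}]\frac{\prod_{e\ni v}S(w_ez)}{S(z)}.$$
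Put
$$\operatorname{mult}(\pi)=\frac1{|\operatorname{Aut}\pi|}\prod_{e\text{ bounded}}w_e\prod_{v\text{ not special}}H(v)\prod_{v\text{ special}}m(v).$$

**Diagrams.** A *diagram* $\Phi$ is a finite graph with $n$ labelled legs and any number of unlabelled legs. We call its vertices *sites*, its edges *links*, and its connected components *clusters*. Each site has a colour and at least one half-edge. Each half-edge, legs included, carries a nonnegative integer, and hence an index $(a,k)$.

A site whose half-edges carry the integers $\mathbf k$ has one of three types.

| Type | Special vertices it contains | Weight |
|---|---|---|
| plain | one, of order $\lVert\mathbf k\rVert+3$ | $\binom{\lvert\mathbf k\rvert}{\mathbf k}$ |
| Euler | one, of order $\lVert\mathbf k\rVert+2$ | $\chi\omega\,\mathsf a_{\mathbf k}$ |
| split | an ordered pair, of orders $j,j'\ge2$ with $j+j'=\lVert\mathbf k\rVert+2$, joined by a *bar* | $\chi\omega\,\mathsf b^{j,j'}_{\mathbf k}$ |

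A link with indices $i,j$ has weight $K_{ij}$. An unlabelled leg with index $i$ has weight $\theta_i$. The $r$-th labelled leg, with index $(a,k)$, has weight $[e_a\psi^k]\big(\psi^{k_r}\rho(\psi)e_{a_r}\big)\gamma_r$. Define
$$w(\Phi)=\pm\prod_{\text{clusters }C}\int_X(\chi\omega)^{b_1(C)}\prod(\text{weights in }C).$$
The sign is the Koszul sign of sorting the $\gamma_r$ into clusters. Since $\omega^2=0$, every contributing cluster has at most one cycle.

**Linked covers.** For each diagram, choose any distinct positions in $Y$ for its special vertices. A *linked cover* $(\Phi,\pi)$ is a diagram together with a cover having exactly these special vertices. The components of $\Gamma$ are coloured compatibly with the sites, and automorphisms preserve all decorations.

The *total graph* is $\Gamma$ together with the bars and links. A link at a split site is attached to its first vertex. The genus of the total graph includes the vertex genera. Put $\nu(\Phi,\pi)=\prod\nu_a^{2g'-2+n'}$. This product is over the components of $\Gamma\cup\{\text{bars}\}$, where $a$ is the colour, $g'$ the genus and $n'$ the number of attached half-edges of $\Phi$. In cases (R) and (L) it equals $1$.

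**Theorem 1.** *In each of the cases* (R), (L), (C), *and for all classes $\gamma_i$,*
$$\Big\langle\prod_{i=1}^n\tau_{k_i}(e_{a_i}\gamma_i)\Big\rangle^\Omega_{g,d,\eta}=\sum_{(\Phi,\pi)}\frac{w(\Phi)\,\nu(\Phi,\pi)}{|\operatorname{Aut}\Phi|}\operatorname{mult}(\pi).$$
*The sum is over linked covers whose total graph is connected of genus $g$. It has finitely many nonzero terms.*

Suppose $\Omega=1$ and all $\gamma_i=\omega$. Then the only contributing diagram consists of $n$ plain sites with one leg each, and we recover [CJMR].

For the untwisted theory of $(\mathbb P^1,0,\infty)$, the general rule is as follows. Distribute the descendants of $1$ among the descendants of $\omega$ in all ways. Place each resulting group $\mathbf k$ at a vertex of order $\|\mathbf k\|+3$, with multiplicity $\binom{|\mathbf k|}{\mathbf k}m(v)$.

### 2.4 The sum over partitions

Let $\mathbf t=\sum\mathbf t_{a,k}e_a\psi^k$, where each $\mathbf t_{a,k}$ is a general element of $H^*(X)$ with formal coordinates of matching parity. The $\mathbf t_{a,k}$ lie in the commutative ring
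$$\mathcal A=\big(H^*(X)\otimes\mathbb C[[\kappa,\text{coordinates}]]\big)_{\rm even}.$$
Let $Z^\Omega_{d,\eta}(\mathbf t)=\sum_{g,n}\frac1{n!}\langle\mathbf t,\dots,\mathbf t\rangle^{\Omega,\bullet}_{g,d,\eta}$ be the series of disconnected invariants. By (1), summing over $g$ loses no information.

For a tuple of partitions $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^N)$, put
$$W_{\boldsymbol\lambda}(t)=\sum_a\nu_aW\big((\nu_a^kt_{a,k})_k\big)\Big|_{\lambda^a},\qquad G_{\boldsymbol\lambda}(t)=\sum_aG\big((\nu_a^kt_{a,k})_k\big)\Big|_{\lambda^a},$$
$$M_{\boldsymbol\lambda}=\prod_a\Big(\frac{\dim\lambda^a}{\nu_a^{|\lambda^a|}\,|\lambda^a|!}\Big)^{2-2h}.$$
In case (R), multiply $M_\lambda$ by $\prod_j\mathbf f_{\eta^j}(\lambda)$. Here $\mathbf f_\eta(\lambda)$ is the scalar by which the class sum of $\eta$ acts in the representation $\lambda$.

**Theorem 2.** *In each of the cases* (R), (L), (C), *and for each $\boldsymbol\lambda$, the equations*
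$$\mathbf u_i=(\rho\mathbf t+\theta)_i+\sum_jK_{ij}\,\partial_jW_{\boldsymbol\lambda}(\mathbf u)\tag{2}$$
*have a unique formal solution in $\mathcal A$. Evaluating $W_{\boldsymbol\lambda}$, $G_{\boldsymbol\lambda}$ and their derivatives at this solution, we have*
$$Z^\Omega_{d,\eta}=\sum_{|\boldsymbol\lambda|=d}M_{\boldsymbol\lambda}\exp\int_X\Big[W_{\boldsymbol\lambda}-\tfrac12\sum_{i,j}K_{ij}\,\partial_iW_{\boldsymbol\lambda}\,\partial_jW_{\boldsymbol\lambda}+\chi\omega\Big(G_{\boldsymbol\lambda}-\tfrac12\operatorname{tr}\log\big(1-K\,\partial^2W_{\boldsymbol\lambda}\big)\Big)\Big].$$

Lemma 5 below shows that $\partial_lW$ is a regularised power sum of the quantities $\zeta(\lambda_i-i+\frac12)$. In terms of these quantities, (2) has the form of logarithmic Bethe equations with quantum numbers $\lambda_i-i+\frac12$.

### 2.5 The spectrum

Let $\Omega$ be as in (C). Let $\mathcal F=\bigoplus_d\mathcal F_d$ be the Fock space of the relations $[\alpha^a_w,\alpha^b_{w'}]=w\,\delta_{ab}\delta_{w+w',0}$. Define
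$$H_{a,k}=\sum_{2g-1+n>0}\frac1{n!}\sum_{\substack{w_i\ne0,\ \sum w_i=0\\ a_1,\dots,a_n}}\Big(\int_{\mathrm{DR}_g(0,w_1,\dots,w_n)}\psi_1^k\,\Omega(e_a,e_{a_1},\dots,e_{a_n})\Big):\!\alpha^{a_1}_{w_1}\cdots\alpha^{a_n}_{w_n}\!:$$
where $\mathrm{DR}$ is the double ramification cycle. These are the Hamiltonians of [BR], with $i\hbar=1$, zero modes set to zero, and the Hodge factor of [BR] absorbed into $\Omega$. They commute by [BR]. For $\Omega=1$ they are the operators of [CJMR] with the genus variable set to $1$.

**Theorem 3.** *The module $\mathcal F_d[[\kappa]]$ has a basis of common eigenvectors of the $H_{a,k}$, indexed by the tuples $\boldsymbol\lambda$ of size $d$. The eigenvalues are*
$$E_{a,k}(\boldsymbol\lambda)=\sum_i\big(\psi^k\rho(\psi)e_a\big)_i\,\partial_iW_{\boldsymbol\lambda}(u),\qquad\text{where }u=\theta+K\,\partial W_{\boldsymbol\lambda}(u).$$

**Corollary 4.** *The eigenvalues of the quantum KdV Hamiltonians $G_k^{\sf KdV}(\epsilon)$ of* [IR1], *with zero mode $c$, are given by elements of $\mathbb Q[c,Q_2,Q_3,\dots][[\epsilon]]$. These elements are homogeneous of weight $k+2$, where $c$ has weight $1$ and $\epsilon$ has weight $-1$.*

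## 3. The untwisted theory

Put $\phi(z)=z-\sum_kt_kz^k/k!$. Let $\zeta(x)\in\mathbb Q[x][[t]]$ be its compositional inverse, and let $z_0=\zeta(0)$. All functions below are polynomial at each order in the formal variables, so substitution and integration are well defined.

Define a linear functional by $P(x^j)=j!\,Q_{j+1}$, so that $P(1)=0$. For a function $U(z)$ put
$$\tilde P(U)=P(U\circ\zeta),\qquad I(U)=-\int_0^{z_0}\phi\,U'dz=\int_0^{z_0}U\phi'dz-t_0U(0),\qquad\Sigma=\tilde P+I.$$

**Lemma 5.** *Let $L=\log\frac{\zeta(x)-\zeta(y)}{x-y}$. Then*
$$\partial_lW=\Sigma\Big(\frac{z^{l+1}}{(l+1)!}\Big),\qquad \partial_k\partial_lW=\frac{P(\zeta'\zeta^{k+l})+\int_0^{z_0}z^{k+l}dz}{k!\,l!},$$
$$G=\tfrac12P_xP_yL-P_x\int_0^xL\,dy.$$

*Proof.* Lagrange inversion gives $U(\zeta(x))=U(x)+\sum_{n\ge1}\frac1{n!}\partial_x^{n-1}\big((x-\phi(x))^nU'(x)\big)$. Hence
$$\partial_{k_1}\cdots\partial_{k_n}\frac{\zeta^{l+1}}{(l+1)!}\Big|_{t=0}=\binom{|\mathbf k|+l}{\mathbf k,\,l}\frac{x^{\|\mathbf k\|+l+1}}{(\|\mathbf k\|+l+1)!},\tag{3}$$
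which is read as zero if the exponent is negative. Applying $P$ gives all the terms of $\partial_lW$ except those containing $Q_0$.

The series $I(z^{l+1}/(l+1)!)$ vanishes at $t=0$. Since $\phi(z_0)=0$, its $t_k$-derivative is $\binom{k+l}kz_0^{k+l+1}/(k+l+1)!$. By (3) at $x=0$, it supplies exactly the $Q_0$ terms. This proves the first formula.

The second formula follows from the first and $\partial_k\zeta=\zeta'\zeta^k/k!$. For the third, use (3) with $l=0$ and expand the logarithm. This shows that the Taylor coefficients of $L$ are the $L_{\mathbf k}$, and the definitions of $\mathsf a_{\mathbf k}$ and $\mathsf b_{\mathbf k}$ give the result. ∎

**Proposition 6.** *For $\Omega=1$ and any $h,m$,*
$$Z_{d,\eta}(\mathbf t)=\sum_{|\lambda|=d}M_\lambda\exp\int_X\big[W_\lambda(\mathbf t)+\chi\omega\,G_\lambda(\mathbf t)\big].$$

*Proof.* Choose bases $\alpha_i$ of $H^{1,0}(X)$ and $\beta_i$ of $H^{0,1}(X)$ with $\int\alpha_i\beta_j=\delta_{ij}$. Write
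$$\mathbf t_k=t_k+\sum_i(s^i_k\alpha_i+\beta_i\bar s^i_k)+p_k\omega.$$
This ordering gives the sign convention of [OP2]. The exponent in the proposition is
$$F=\sum_lp_l\,\partial_lW(t)+\sum_{i,k,l}s^i_k\bar s^i_l\,\partial_k\partial_lW(t)+\chi G(t).$$
At $t=0$ it equals $\sum p_lQ_{l+2}+\sum\binom{k+l}ks^i_k\bar s^i_lQ_{k+l+1}$. There the proposition is the generating-series form of [OP2, Theorems 1 and 2].

*The constraints.* Theorem 3 of [OP2] states that $\mathsf L_kZ_{d,\eta}=0$ for $k\ge-1$, where
$$\mathsf L_k=D+\chi\widehat C+\frac\chi2\sum_{a+b=k}\widehat{z^a}\,\widehat{z^b}+\delta_{k,-1}\Big(t_0p_0+\sum_is_0^i\bar s_0^i\Big)+\delta_{k,0}\frac\chi2t_0^2 .$$
The hat is the linear map with $\widehat{z^j}=j!\,\partial/\partial p_{j-1}$ and $\widehat1=0$. With $(l)_{k+1}=l(l+1)\cdots(l+k)$,
$$D=\sum_{l\ge0}(l)_{k+1}\Big((t_l-\delta_{l1})\partial_{t_{k+l}}+\sum_i\bar s^i_l\partial_{\bar s^i_{k+l}}\Big)+\sum_{l\ge0}(l+1)_{k+1}\Big(p_l\partial_{p_{k+l}}+\sum_is^i_l\partial_{s^i_{k+l}}\Big),$$
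$$C(z)=\sum_{l\ge0}(t_l-\delta_{l1})\,\frac{d(l)_{k+1}}{dl}\,\frac{z^{k+l}}{(k+l)!}.$$
Terms with a negative index are omitted.

The only term of $\mathsf L_k$ that lowers the degree in the variables $t$ is $-(k+1)!\,\partial_{t_{k+1}}$. A solution of all the constraints is therefore determined by its value at $t=0$. It remains to prove $\mathsf L_ke^F=0$.

Put $\xi(z)=z^{k+1}$ and $\Xi(z,w)=\frac{\xi(z)-\xi(w)}{z-w}$. Write $p(z)=\sum p_lz^l/l!$, and similarly for $s^i$ and $\bar s^i$. Comparing coefficients gives
$$D\phi=\xi\phi',\qquad D\bar s^i=\xi(\bar s^i)',\qquad Ds^i=(\xi s^i)',\qquad Dp=(\xi p)',$$
$$C(z)=t_0\,\Xi(z,0)-\int_0^z\Xi(z,w)\phi'(w)\,dw.$$
From $\phi(\zeta(x))=x$ we get $D\zeta=-\xi(\zeta)$. Consequently,
$$Df=(\xi f)'\quad\Longrightarrow\quad D\int_0^{\zeta(x)}f\,dz=-\xi(0)f(0).\tag{4}$$

*The terms in $p$ and $s\bar s$.* By Lemma 5, the first two summands of $F$ are
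$$P\int_0^{\zeta(x)}p\,dz-\int_0^{z_0}\phi p\,dz\qquad\text{and}\qquad\sum_i\Big(P\,\partial_x\!\int_0^{\zeta(x)}s^i\bar s^i\,dz+\int_0^{z_0}s^i\bar s^i\,dz\Big).$$
Apply (4) to $p$, $\phi p$ and $s^i\bar s^i$, and use $P(1)=0$. We find that $D$ sends these summands to $-\xi(0)t_0p_0$ and $-\xi(0)\sum s_0^i\bar s^i_0$. This cancels the $\delta_{k,-1}$ term of $\mathsf L_k$.

*The terms in $\chi$.* By Lemma 5, $\widehat U$ acts on $e^F$ as multiplication by $\Sigma(U)$. So we must show
$$DG+\Sigma(C)+\tfrac12\Sigma_z\Sigma_w\Xi+\tfrac12t_0^2\,\Xi(0,0)=0.\tag{5}$$
Put $J(z)=\int_{z_0}^z\Xi(z,w)\phi'(w)\,dw$. Then $C=-I_w\Xi-J$. Also $DL=-\Xi(\zeta(x),\zeta(y))$, so
$$DG=-\tfrac12\tilde P_z\tilde P_w\Xi+\tilde P(J).$$
Since $\Xi$ is symmetric, all terms of (5) containing $\tilde P$ cancel. What remains is
$$-I(J)-\tfrac12I_zI_w\Xi+\tfrac12t_0^2\,\Xi(0,0).$$
Let $J_1=\int_0^{z_0}\Xi(0,w)\phi'(w)dw$ and $J_2=\int_0^{z_0}\!\int_0^{z_0}\Xi\,\phi'(z)\phi'(w)\,dz\,dw$. Then
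$$I(J)=-\tfrac12J_2+t_0J_1,\qquad I_zI_w\Xi=J_2-2t_0J_1+t_0^2\,\Xi(0,0).$$
The remainder is therefore zero. ∎

## 4. Twisting, and the proof of Theorem 2

Let $Z^0$ be the value of $Z^\Omega$ at $\kappa=0$. In case (C), it weights a component of colour $a$, genus $g$ and with $n$ markings by $\nu_a^{2g-2+n}$. By (1), this weight equals $\nu_a^{-d\chi}\prod\nu_a^{k_i+\deg\gamma_i/2}$, where $d$ is the degree of the component. Applying Proposition 6 to each colour gives, in all three cases,
$$Z^0_{d,\eta}(\mathbf t)=\sum_{|\boldsymbol\lambda|=d}M_{\boldsymbol\lambda}\exp\int_X\big[W_{\boldsymbol\lambda}(\mathbf t)+\chi\omega\,G_{\boldsymbol\lambda}(\mathbf t)\big].\tag{6}$$

Let $\iota:X\to X\times X$ be the diagonal. View a series in $\mathbf t$ as a sequence of graded-symmetric multilinear forms. Let $\Delta$ be the second-order operator that inserts $\iota_*K$ into two arguments of each form.

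**Lemma 7.** $Z^\Omega_{d,\eta}(\mathbf t)=\big(e^{\Delta/2}Z^0_{d,\eta}\big)(\rho\mathbf t+\theta)$.

*Proof.* In case (R) there is nothing to prove.

Case (L) is the quantum Riemann–Roch theorem [CG, Theorem 1], in the form given by [Gi, Proposition 7.3]. The Grothendieck–Riemann–Roch calculation of [CG] applies equally to a product of twistings. For each parameter $\mu=\mu_{ij}$, it expresses $\partial_\mu Z^\Omega$ as the sum of two terms:

* the insertion of $\rho^{-1}(\partial_\mu\rho)(\mathbf t-\psi)$ at one new marking;
* half the insertion of $\iota_*\big(\rho(\psi)^{-1}\rho(\psi')^{-1}\partial_\mu K\big)$ at two new markings.

The exceptional terms from $\overline M_{0,3}(X,0)$ and $\overline M_{1,1}(X,0)$ vanish. These spaces have virtual dimension $1$, while the integrands have degree at least $j+1\ge2$. By the chain rule, the right side of the lemma satisfies the same differential equations. The two sides agree when all $\mu_{ij}=0$.

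In case (C), Teleman's theorem [Te], in the form of [PPZ], writes $\Omega_{g,n}$ as a sum over stable graphs. Legs carry $\rho$ and edges carry $K$. Each vertex carries the degree zero theory with $r\ge0$ additional insertions of $\theta$, which are then forgotten, with weight $1/r!$.

Since $h\ge1$, every rational component of a stable map is contracted. Hence the descendant classes are pulled back from $\overline M_{g,n}$. Integrate the graph sum against the Gromov–Witten class of $X$. The splitting axiom puts the diagonal on each edge. The projection formula turns each forgotten point into an insertion of $\theta\otimes1$. As $\theta=O(\psi^2)$, the boundary corrections to the pulled-back $\psi$ classes vanish.

The result is the Wick expansion of the right side, apart from vertices that become unstable when their $r$ insertions of $\theta$ are removed. Such a vertex has type $(0,n)$ with $n\le2$, or type $(1,0)$. For $r>0$ it vanishes because $2r>\dim\overline M_{g,n+r}$. For $r=0$ only an isolated genus one vertex remains, and its $N$ colours give $\Omega_{1,0}=N$. ∎

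Put $\tilde{\mathbf t}=\rho\mathbf t+\theta$. Consider connected graphs $C$ with legs, whose vertices have type $W$ or $G$ and whose half-edges carry indices. Let $n_G(C)$ be the number of vertices of type $G$. Let $A_{\boldsymbol\lambda}(C)\in\mathcal A$ be the product of the following factors: $\tilde{\mathbf t}_i$ for each leg, $K_{ij}$ for each edge, and the corresponding partial derivative at $0$ of $W_{\boldsymbol\lambda}$ or $G_{\boldsymbol\lambda}$ for each vertex.

**Lemma 8.**
$$Z^\Omega_{d,\eta}=\sum_{|\boldsymbol\lambda|=d}M_{\boldsymbol\lambda}\exp\sum_C\frac1{|\operatorname{Aut}C|}\int_X(\chi\omega)^{b_1(C)+n_G(C)}A_{\boldsymbol\lambda}(C).\tag{7}$$

*Proof.* Apply $e^{\Delta/2}$ to each summand of (6). By Wick's theorem, the result is the exponential of a sum over connected graphs. The multilinear form at a vertex is a scalar times $\int_X\gamma_1\cdots\gamma_n$, with an extra factor $\chi\omega$ in the integrand at a $G$ vertex.

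Edges occur only when $m=0$, and then $\chi\omega$ is the Euler class of $X$. Hence
$$\int_{X\times X}(\gamma\times\gamma')\,\iota_*K_{ij}=\int_X\gamma\gamma'K_{ij},\qquad\iota^*\iota_*K_{ij}=\chi\omega\,K_{ij}.$$
These identities include the odd Künneth components of the diagonal. Contract a spanning tree of $C$ using the first identity. Then contract the remaining $b_1(C)$ loops using the second. ∎

*Proof of Theorem 2.* Since $\kappa$ divides $K$, iteration gives a unique solution of (2). The iteration shows that $\mathbf u_i$ is the sum of everything that can be attached to a half-edge of index $i$ in a tree of $W$ vertices: either a leg, or an edge followed by a rooted tree.

Since $\omega^2=0$, only three kinds of graph contribute to (7).

1. *Trees of $W$ vertices.* Those with a distinguished vertex sum to $W_{\boldsymbol\lambda}(\mathbf u)$. Those with a distinguished edge sum to $\frac12\sum K_{ij}\partial_iW_{\boldsymbol\lambda}(\mathbf u)\partial_jW_{\boldsymbol\lambda}(\mathbf u)$. A tree has one more vertex than it has edges, so the difference counts each tree once.
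2. *Trees with one $G$ vertex.* These sum to $G_{\boldsymbol\lambda}(\mathbf u)$.
3. *Graphs of $W$ vertices with one cycle.* Those with a cycle of length $r\ge1$ sum to $\frac1{2r}\operatorname{tr}\big(K\,\partial^2W_{\boldsymbol\lambda}(\mathbf u)\big)^r$. Summing over $r$ gives $-\frac12\operatorname{tr}\log(1-K\,\partial^2W_{\boldsymbol\lambda}(\mathbf u))$.

The last two kinds carry the factor $\chi\omega$. Adding the three contributions gives the theorem. ∎

## 5. Proof of Theorem 1

We use the stationary correspondence in its disconnected form. For $N=1$ and $\nu_1=1$ it reads
$$\sum_{|\lambda|=d}M_\lambda\,Q_{j_1}(\lambda)\cdots Q_{j_r}(\lambda)=\sum_\pi\operatorname{mult}(\pi),\tag{8}$$
where $\pi$ runs over covers with special vertices of orders $j_1,\dots,j_r$.

For $j_i\ge2$, the left side is $\langle\prod\tau_{j_i-2}(\omega)\rangle^\bullet_{d,\eta}$ by [OP1]. The right side is obtained as in [CJMR]. One degenerates $X$ to the union of rational curves whose dual graph is $Y$, subdivided at the chosen points, and applies [Li]. The numbers $m(v)$ are the one-point invariants of [OP1, Theorem 2], and isolated vertices are contracted components.

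Formula (8) also holds when some $j_i<2$. A vertex of order $0$ is isolated and has multiplicity $1=Q_0$. Balancing excludes order $1$, and negative orders do not occur.

**The disconnected sum.** Expand the exponential in (7), write $\tilde{\mathbf t}=\rho\mathbf t+\theta$, and polarise in $\mathbf t$. The two kinds of leg become labelled and unlabelled legs. By §2.2, a $W$ vertex is a plain site, and a $G$ vertex is a sum of Euler and split sites. So a diagram $\Phi$ contributes $w(\Phi)/|\operatorname{Aut}\Phi|$, times a monomial in the $\nu_a$, times
$$\sum_{\boldsymbol\lambda}M_{\boldsymbol\lambda}\prod_{v\text{ special}}Q_{o(v)}\big(\lambda^{\text{colour}(v)}\big).$$
Applying (8) in each colour turns this into a sum over linked covers.

**The powers of $\nu_a$.** For a disconnected graph, let $2g-2$ denote the sum of this quantity over its components. The local Riemann–Hurwitz condition gives
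$$2g(\Gamma)-2+d\chi+\ell(\eta)=\sum_{v\text{ special}}(o(v)-2).\tag{9}$$
For a single site, the table in §2.3 gives
$$\sum_{v\text{ in the site}}(o(v)-2)+2\,\#\{\text{bars in the site}\}=\begin{cases}\|\mathbf k\|+1&\text{if it is plain,}\\ \|\mathbf k\|&\text{otherwise.}\end{cases}\tag{10}$$
In the expansion, a plain site carries $\nu_a^{|\mathbf k|+1}$ and any other site carries $\nu_a^{|\mathbf k|}$. In case (C), $M_{\boldsymbol\lambda}$ carries $\nu_a^{-\chi|\lambda^a|}$. Each bar raises $2g-2$ by $2$. So (9) and (10), applied in each colour, show that the product of these factors is $\nu(\Phi,\pi)$.

**The genus.** Consider a nonzero term of order $\kappa^j$, with $e$ links, $r$ unlabelled legs and $s$ plain sites. Give $\psi$ and $\omega$ degree $1$, and give $\kappa$ degree $-1$. Then $\rho$, $\theta$ and $K$ are homogeneous of degrees $0$, $1$ and $-1$.

Each cluster integrand has complex degree $1$. It follows that the leg and link weights have total complex cohomological degree $s-e$. Homogeneity then gives
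$$\sum_{\text{half-edges}}k=j+\sum_i(k_i+\tfrac12\deg\gamma_i)+r-s.$$
There are $n+r+2e$ half-edges, and each link raises $2g-2$ by $2$. By (9) and (10), the genus $g$ of the total graph satisfies
$$2g-2+d\chi+\ell(\eta)=\sum_{\text{half-edges}}k-(n+r+2e)+s+2e.$$
Together these two equations give (1). So the tropical and algebraic genera agree.

For fixed $g$ and fixed insertions, (1) determines $j$. This bounds $e$, $r$ and all the indices, so the sum is finite.

**Connectedness.** The weighted number of connected covers with prescribed special vertices does not depend on their positions, because it is determined by (8) through inclusion–exclusion. All weights are multiplicative over the components of the total graph. Hence the tropical generating series, with variables recording $d$ and the parts of $\eta$, is the exponential of its connected part. The same holds for the Gromov–Witten series. Taking logarithms proves the theorem. ∎

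## 6. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Let $X$ be an elliptic curve. We first recall the trace formula
$$\operatorname{tr}_{\mathcal F_d}\big(H_{a_1,k_1}\cdots H_{a_n,k_n}\big)=\sum_g\Big\langle\prod_i\tau_{k_i}(e_{a_i}\omega)\Big\rangle^{\Omega,\bullet}_{g,d}.\tag{11}$$

Degenerate $X$ to a cycle of rational curves, with one point condition on each. We use the cycle-valued degeneration formula as in [ObP, §1]. Consider a connected relative map to one of these curves.

* If it carries the marking, its class pushes forward to $\mathrm{DR}_g(0,w)$.
* If it carries no marking, it contributes zero unless it is a trivial cylinder.

Trivial cylinders disappear on stabilisation. The gluing axiom of $\Omega$ then inserts $\sum_ae_a\otimes e_a$ at each remaining node. A closed chain of cylinders has weight $\Omega_{1,0}=N$, which is the number of ways to colour it.

So the right side of (11) is a sum over covers of a circle with coloured edges. The vertex weights are the coefficients of the $H_{a_i,k_i}$, and an edge of weight $w$ between two marked vertices contributes $w$. This is the Wick expansion of the trace in the monomial basis of $\mathcal F_d$, which proves (11).

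Now take $\mathbf t=\omega\sum p_{a,k}e_a\psi^k$ in (7). Here $\chi=0$ and $M_{\boldsymbol\lambda}=1$, so only trees of $W$ vertices with exactly one leg $\rho\mathbf t$ contribute. Rooting each tree at this leg gives
$$Z^\Omega_d=\sum_{|\boldsymbol\lambda|=d}\exp\sum_{a,k}p_{a,k}E_{a,k}(\boldsymbol\lambda).$$
Together with (11), this shows that for every polynomial $f$,
$$\operatorname{tr}_{\mathcal F_d}f\big((H_{a,k})\big)=\sum_{|\boldsymbol\lambda|=d}f\big((E_{a,k}(\boldsymbol\lambda))\big).\tag{12}$$

Modulo $\kappa$ we have $E_{a,k}=\nu_a^{k+1}Q_{k+2}(\lambda^a)$, and these functions separate the tuples $\boldsymbol\lambda$. Choose a finite linear combination $H$ of the $H_{a,k}$ whose corresponding values $E(\boldsymbol\lambda)$, for $|\boldsymbol\lambda|=d$, are distinct modulo $\kappa$.

By (12) and Newton's identities, the characteristic polynomial of $H$ is $\prod(x-E(\boldsymbol\lambda))$. The differences of its roots are units in $\mathbb C[[\kappa]]$. Lagrange interpolation therefore gives rank one projectors $\Pi_{\boldsymbol\lambda}$, polynomial in $H$, which sum to the identity. Each $H_{a,k}$ commutes with $\Pi_{\boldsymbol\lambda}$. By (12), it acts on the image by $\operatorname{tr}(H_{a,k}\Pi_{\boldsymbol\lambda})=E_{a,k}(\boldsymbol\lambda)$. ∎

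*Proof of Corollary 4.* The operators of [IR1] with $c=0$ are the $H_k$ of the rank one theory $\Omega=\sum_j\kappa^jc_j(\mathbb E)$, with $\kappa=-\epsilon$. Mumford's formula gives
$$\rho(\psi)=\sum_l\rho_l\psi^l=\exp\Big(-\sum_{r\ge1}\frac{B_{2r}}{2r(2r-1)}(\kappa\psi)^{2r-1}\Big).$$
The equation $u=\theta+K\,\partial W(u)$ can be solved over $\mathbb Q[Q_2,Q_3,\dots][[\kappa]]$, before evaluating at any partition.

Give $\kappa$ weight $-1$ and $t_k$ weight $1-k$. Then $W$ has weight $3$, so $\partial_lW$ has weight $l+2$. Also $\theta_k$ has weight $1-k$, and $K_{kl}$ has weight $-k-l-1$. By iteration, $u_k$ has weight $1-k$. Hence
$$E_k=\sum_l\rho_l\,\partial_{k+l}W(u)$$
has weight $k+2$. At $\kappa=0$ it equals $Q_{k+2}$, so our labelling by partitions agrees with that of [Du, RY].

Finally, the string equation gives $\partial_cG_k^{\sf KdV}=G_{k-1}^{\sf KdV}$. So the eigenvalue for general $c$ is $\sum_{j=0}^{k+2}\frac{c^j}{j!}E_{k-j}$, where $E_{-1}=0$ and $E_{-2}=1$. This has weight $k+2$. ∎

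The same weight count applies to every theory $\exp\sum\mu_j\kappa^j\operatorname{ch}_j(\mathbb E)$, and in particular to the quantum intermediate long wave hierarchy.

## 7. Examples

These computations illustrate the theorems and are not used in the proofs.

**A non-stationary count.** We have $\mathsf a_{(3)}=-\frac{11}6$ and $\mathsf b^{2,2}_{(3)}=\frac1{12}$. For $\langle\tau_3(1)\rangle$ on $\mathbb P^1$ in genus $0$ and degree $2$, there are two linked covers. One has a four-valent Euler vertex and multiplicity $\frac14$. The other consists of two sheets joined by a bar. The total is $2\big(-\frac{11}{24}+\frac1{12}\big)=-\frac34$, in agreement with the $J$-function of $\mathbb P^1$.

**The one-loop term.** For $\Omega=e^{\kappa c_1(\mathbb E)}$ and $\mathbf t=0$, the exponent in Theorem 2 is
$$\chi\Big[-\frac\kappa8Q_3+\frac{\kappa^2}{144}\Big(\frac12Q_2-\frac5{12}Q_2^2-\frac{17}6Q_4\Big)+O(\kappa^3)\Big].$$
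The term $\frac12Q_2$ comes from the trace. At $\lambda=\emptyset$, the coefficient of $\kappa^2$ is $-\chi/5760$. This equals the degree zero invariant $-\frac\chi2\int_{\overline M_2}c_1(\mathbb E)^3$.

**Quantum KdV to second order.** Theorem 3 gives
$$\begin{aligned}E_k={}&Q_{k+2}+\frac\kappa{24}\big(k(k+3)Q_{k+3}+2Q_2Q_{k+1}\big)\\&+\frac{\kappa^2}{288}\Big(Q_2^2Q_k+Q_3Q_{k+1}+(k^2+2k-1)Q_2Q_{k+2}+\frac{k(3k^3+28k^2+81k+68)}{12}Q_{k+4}\Big)+O(\kappa^3).\end{aligned}$$
The first line is the order treated in [IR2]. For $k=2$ and $\lambda=\emptyset$, the second-order term is $-\kappa^2/120960$. This matches the constant $-\frac1{210}(\epsilon/24)^2$ in the density $g_2^{\sf KdV}$ of [IR1].
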